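# Shortest Path Interdiction in Undirected Graphs: Polylogarithmic Bicriteria Approximations by Rounding Potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deleting a cheap set of edges or vertices so that two terminals end up far apart is a basic task in network interdiction. It is called Length-Bounded Cut when the distance is prescribed, and Shortest Path Interdiction when the budget is. The published approximation ratios for general graphs are polynomial in the size $n$ of the graph, while the known hardness results exclude only constant ratios.

We reduce this gap to a polylogarithmic factor for bicriteria approximation in undirected graphs with arbitrary lengths and costs. In randomized polynomial time we reach a $1-\varepsilon$ fraction of the optimal distance while exceeding the budget by a factor $(\log n/\varepsilon)^{O(1)}$. For edge deletion we can instead exceed the budget by only $1+\varepsilon$ and lose a factor $(\log n/\varepsilon)^{O(1)}$ in the distance. For $k$ terminal pairs we lose a polylogarithmic factor in the cost and $O(\log k)$ in the distance. All three algorithms rest on one rounding theorem for fractional potentials.

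## 1 Introduction

A network can stop being useful long before it is disconnected, because all surviving routes are too long. This has motivated the study of cuts that destroy only the short paths [1], and of the "most vital" edges, whose removal increases a distance the most [3].

Formally, we are given an undirected graph $G$ with non-negative edge lengths, terminals $s,t$, and non-negative deletion costs on the edges or on the non-terminal vertices. Suppose that deleting some set of cost at most $B$ makes the $s$–$t$ distance at least $\Delta$. An *$(\alpha,\beta)$-approximation* finds a set of cost at most $\alpha B$ whose deletion makes the distance at least $\Delta/\beta$. The case $\beta=1$ is Length-Bounded Cut, and the case $\alpha=1$ is Shortest Path Interdiction.

The linear program that covers all short paths is of little help, even if both factors may exceed one. Take a path of $2r$ edges of length zero and cost one, put an undeletable edge of length one parallel to each, and let $\Delta=r$. The linear program has value at most two, whereas distance $\Delta/\beta$ costs at least $r/\beta$.

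We start instead from the approach of Bérczi, Göke, Mendoza-Cadena and Mnich [4] to infeasible systems of difference constraints. They certify a deletion set by a feasible potential with few values, search for that potential, and delete the constraints it violates. Their dynamic program records the potential on the bags of a tree decomposition. We apply the same idea to general graphs, recording only averages of the potential relative to a few nearby centres.

### 1.1 Related Work

For unit lengths and costs, Baier et al. [2] approximate Length-Bounded Cut within $O(|V(G)|^{2/3})$ for edge deletion and within $O(|V(G)|^{1/2})$ for vertex deletion. They also give ratios linear in $\Delta$, whose constants were improved by Chlamtáč and Kolman [6]. Kolman [11] states the problem as a vertex labelling problem and asks to narrow the gap between the upper and lower bounds.

Khachiyan et al. [10] showed that Shortest Path Interdiction is NP-hard to approximate below a factor of two. Lee [12] proved that, under the Unique Games Conjecture, there is no $(c,c)$-approximation for any constant $c$, even in undirected graphs. He asked for better approximation algorithms for the edge versions. A proof of the conjecture was recently announced [15]; our results do not depend on it.

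With several terminal pairs the problem contains Multicut, for which an $O(\log k)$-approximation is known [8]. Exact algorithms for length-bounded multicuts on structured graphs appear in [7].

We use three known techniques: random shifts as in Miller, Peng and Xu [13], the round-or-cut use of the ellipsoid method [5], and lamination from the calculus of variations [14], which underlies Lemma 3.

### 1.2 Our Results

Table 1 lists the results. Here $n=|V(G)|+|E(G)|$. All algorithms run in expected time polynomial in the input size and $1/\varepsilon$, and their guarantees do not depend on the magnitude of the lengths or costs.

| Terminals | Deleted elements | Cost factor | Distance factor | |
|---|---|---|---|---|
| one pair | edges or vertices | $(\log n/\varepsilon)^{O(1)}$ | $1+\varepsilon$ | Theorem 2 |
| one pair | edges | $1+\varepsilon$ | $(\log n/\varepsilon)^{O(1)}$ | Theorem 3 |
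| $k$ pairs | edges or vertices | $(\log n)^{O(1)}$ | $O(\log 2k)$ | Theorem 4 |

*Table 1: Bicriteria guarantees in undirected graphs.*

We know of no earlier algorithm in which both factors are polylogarithmic. By Lee's theorem they cannot both be constant, assuming the conjecture and $\mathsf P\ne\mathsf{NP}$. Thus the bicriteria form of the questions of Kolman and Lee is answered up to polylogarithmic factors. We do not obtain a polylogarithmic guarantee in which the other factor is exactly one.

Section 2 translates the problems into the language of potentials. Section 3 proves the rounding theorem, and Section 4 derives the algorithms.

## 2 Preliminaries

Logarithms are binary. We use continuous random variables for convenience. Sampling them with polynomially many bits changes our estimates by exponentially small amounts.

**Ties and potentials.** A *tied graph* is an undirected graph $H=(V,E)$ together with a family of non-empty vertex sets, called *ties*. A real function on $W\subseteq V$ is *$\sigma$-Lipschitz* if it changes by at most $\sigma$ along every edge of $H[W]$. A *potential* is a $1$-Lipschitz function on $V$. We write $\operatorname{osc}_e\psi=\max_e\psi-\min_e\psi$, and say that $\psi$ *breaks* the tie $e$ if $\operatorname{osc}_e\psi>0$. For a set $X$ of ties, $d_X$ denotes the distance in $H$ when edges have length one and moves inside ties outside $X$ are free.

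Given $G$, its terminals, $B$, $\Delta$ and an integer $L$, we build a tied graph. Represent each edge of length $\ell$ by a path of $\min\{L,\lfloor \ell L/\Delta\rfloor+1\}$ edges.

- For edge deletion, the path of $uv$ runs from $u$ to a new vertex $v'$. The pair $\{v',v\}$ is a tie with the cost of $uv$.
- For vertex deletion, the paths are disjoint. Each vertex $v$, together with the path ends that belong to it, is a tie with the cost of $v$. The ties of terminals are contracted to single vertices.

Finally, contract all ties of cost more than $B$. At most $n$ ties remain. We identify them with the corresponding elements of $G$ and write $c_e$ for their costs.

**Lemma 1.** *Let $X$ be a set of ties and let $s,t$ be terminals. If $\operatorname{dist}_{G-X}(s,t)\ge\Delta$, then $d_X(s,t)\ge L$. Conversely, $\operatorname{dist}_{G-X}(s,t)\ge(d_X(s,t)-n)\Delta/L$. For each $z\in V$, the function $\min\{L,d_X(z,\cdot)\}$ is a potential that breaks only ties of $X$. Every potential $\psi$ that breaks only ties of $X$ satisfies $|\psi(t)-\psi(s)|\le d_X(s,t)$.*

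*Proof.* Simple $s$–$t$ routes in $H$ that use no tie of $X$ correspond to $s$–$t$ paths of $G-X$. An edge of length $\ell$ contributes at least $\min\{L,\ell L/\Delta\}$ and at most $\ell L/\Delta+1$ to such a route. This gives the first two statements. The other two are immediate from the definitions. ∎

**Random shifts.** A random variable $R$ is *geometric* if $\Pr[R\ge i]=2^{-i}$ for $i=0,1,\dots$. The following argument is that of [13].

**Lemma 2.** *Let $(h_z)$ be finitely many reals and $(R_z)$ independent geometric variables. With probability at most $(3/4)^r$, more than $r$ of the values $h_z-R_z$ lie within $1$ of the smallest. In particular, their expected number is at most four.*

*Proof.* Sort the values, using a fixed order of the indices among equal ones. Condition on the set of the first $r$ indices and on all other variables. Each of these $r$ variables is then conditioned only on reaching some threshold. Independently, each exceeds its threshold by at least two with probability $1/4$. If one does, the $(r+1)$-st value is at least two above the smallest. ∎

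**Mixing potentials.** A convex combination of two potentials may break every tie that either of them breaks. The following substitute avoids this. For $A>0$ and $0<\kappa<1$, choose $\xi$ uniformly from $[0,A)$ and put
$$S(r)=\int_0^r\mathbf 1[(y+\xi)\bmod A<\kappa A]\,dy,\qquad \operatorname{mix}(p,q)=p+S(q-p).$$

**Lemma 3.** *Let $\psi',\psi''$ be fixed $\sigma$-Lipschitz functions on $W$, and let $\psi=\operatorname{mix}(\psi',\psi'')$. Then $\psi$ is $\sigma$-Lipschitz and differs from $(1-\kappa)\psi'+\kappa\psi''$ by at most $\kappa A$. For every tie $e\subseteq W$,*
$$\mathbb E\operatorname{osc}_e\psi\le(1-\kappa)\operatorname{osc}_e\psi'+\kappa\operatorname{osc}_e\psi'',$$
$$\Pr[\psi\text{ breaks }e]\le(1-\kappa)\mathbf 1[\psi'\text{ breaks }e]+\kappa\mathbf 1[\psi''\text{ breaks }e]+\tfrac2A(\operatorname{osc}_e\psi'+\operatorname{osc}_e\psi'').$$

*Proof.* The function mix is non-decreasing in both arguments and commutes with adding the same constant to both. Hence it preserves the Lipschitz property. Moreover, $|S(r)-\kappa r|\le\kappa A$ and $\mathbb E S(r)=\kappa r$. The first inequality follows by evaluating mix at the two maxima and at the two minima on $e$.

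On $e$, the values of $\psi''-\psi'$ lie in an interval of length at most $\operatorname{osc}_e\psi'+\operatorname{osc}_e\psi''$. The last term of the second inequality bounds the probability that this interval contains a breakpoint of $S$. Otherwise $S$ has constant slope on it, so $\psi$ agrees on $e$ with $\psi'$ or with $\psi''$ up to a constant. These two cases have probability at most $1-\kappa$ and $\kappa$, respectively. ∎

**Separation.** We use the following form of the ellipsoid method.

**Proposition 1** (Grötschel, Lovász and Schrijver [9]). *Let a rational polytope be given by a strong separation oracle and a bound on its facet complexity. In oracle-polynomial time one can find a point of the polytope or decide that it is empty.*

## 3 Rounding Fractional Potentials

An average $f$ of potentials $\theta$ is a potential, but it may break every tie slightly. Around a centre $z$ we write $f$ as a convex combination of two parts. The *near* part counts the increments of $\theta$ at values close to $\theta(z)$, so its range is smaller. The *far* part rarely changes along an edge, so it can be scaled up and given a small coefficient. We round both parts recursively and mix the results.

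Even a factor of two per level would be too large a loss. We therefore track the weight that each increment of $\theta$ receives, and we let all branches of the recursion use the same centres.

Fix $0<\varepsilon\le1/10$, an integer $L$, and a tied graph with at most $L^{20}$ vertices and ties. Let $\lambda$ be the least power of two above $C\varepsilon^{-1}\log L$, where $C$ is a large absolute constant. Put
$$\mu=\lambda^9,\qquad\kappa=1/\mu,\qquad\delta=5\lambda/\mu,\qquad D=3\lceil\log_\mu L\rceil .$$
We assume $L\ge\mu^{10}$. Then $(2D+3)\log\mu\le\lambda-2$ and $(1+4/\lambda)^{D+1}\le1+\varepsilon/2$.

The *amplitudes* are those numbers $A=L/(\lambda^2\mu^i)$, $i=0,1,\dots$, that are at least one. There are at most $D/3$ of them. We write $T_A=\mu^3A$.

Let $\Theta$ be the set of pairs $(\theta,X)$ in which $\theta:V\to\{0,\dots,L\}$ is a potential and $X$ is a set of ties containing all those that $\theta$ breaks. For such a pair, an amplitude $A$, a vertex $z$ and $\tau\in\{0,\dots,L\}$, define
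$$\eta=2^{-\lambda}(1+1/T_A)^{|\tau-\theta(z)|},\qquad\varphi_{A,z}(\tau)=\frac{\eta}{1+\eta},\qquad\chi_{A,z}(\tau)=\frac1{1+\eta}.$$
So $\varphi_{A,z}$ and $\chi_{A,z}$ are smooth indicators of being far from and near to $\theta(z)$. Each changes by a factor of at most $1+1/T_A$ when $\tau$ changes by one. Also,
$$|\varphi_{A,z}(\tau+1)-\varphi_{A,z}(\tau)|\le\frac2{T_A}\varphi_{A,z}(\tau)\chi_{A,z}(\tau),\qquad\sum_\tau\chi_{A,z}(\tau)\le3\lambda T_A. \tag{1}$$
The first inequality is a direct calculation. For the second, $\eta\ge1$ once $|\tau-\theta(z)|\ge\lambda T_A$, and from there on the bound $\chi_{A,z}\le1/\eta$ decays geometrically. Sums over $\tau$ always run from $0$ to $L-1$.

Associate with $(\theta,X)$ the vector with coordinates
$$f(v)=\theta(v),\qquad x_e=\mathbf 1[e\in X],\qquad m_{A,z}(v)=\varphi_{A,z}(\theta(v)).$$
Let $\mathcal P$ be the convex hull of these vectors. Its dimension and the encoding length of its vertices are polynomial in $L$.

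For the rest of the section we are given a rational vector $(f,x,m)$. We will either separate it from $\mathcal P$ or round it. We may assume $0\le f\le L$, $0\le x\le1$, $m\ge0$ and $m_{A,v}(v)\le2^{-\lambda}$, since these inequalities are valid for $\mathcal P$.

### 3.1 Centres and the Decomposition Tree

Choose independent geometric variables $R_z$ for $z\in V$. For an amplitude $A$ and an integer *level* $0\le j<\lambda$, put
$$\rho_{A,j,z}(v)=\min\{2^jm_{A,z}(v),3\lambda\}-R_z,\qquad\rho_{A,j}(v)=\min_z\rho_{A,j,z}(v).$$
Call $z$ an *$(A,j)$-centre of $v$* if $\rho_{A,j,z}(v)\le\rho_{A,j}(v)+1$.

By Lemma 2 and a union bound, the following holds with probability at least $1/2$: all $R_z$ are at most $\lambda$, and every vertex has at most $\lambda$ centres for each pair $(A,j)$. We resample until it holds and then fix the $R_z$. Since $\rho_{A,j}(v)\le\rho_{A,j,v}(v)\le1$, every $(A,j)$-centre $z$ of $v$ satisfies
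$$2^jm_{A,z}(v)\le2\lambda. \tag{2}$$

We now define a rooted tree. Each node $N$ has an amplitude $A$, a depth $d$, and two functions $g_N(\tau)$ and $\omega_N(\tau)$ that also depend on $\theta$. The root has amplitude $L/\lambda^2$, $g(\tau)=\tau$ and $\omega=1$. A node is a *leaf* if $A<\mu$ or $d=D$, and *inner* otherwise.

An *option* of an inner node $N$ is a triple $o=(j,z,z')$ with $z,z'\in V$ and $0\le j\le J_d:=(2d+3)\log\mu$. Dropping the subscript $A$, put $\beta_o=4\lambda2^j/\mu^3$ and
$$g^o=g_N+A\Bigl(j+\mu^2\omega_N\varphi_z+2\lambda\bigl(2^j\varphi_z-R_z-2^j\varphi_{z'}+R_{z'}\bigr)\Bigr),$$
$$\omega^o=(1+1/\lambda)\,\omega_N+\beta_o(\varphi_z\chi_z+\varphi_{z'}\chi_{z'}).$$
The term added to $g_N$ is a penalty that will decide where the option is used.

The option has a *near child* $N'$ of amplitude $A/\mu$ and a *far child* $N''$ of amplitude $A$. Write $\partial g(\tau)=g(\tau+1)-g(\tau)$. The children are given by $g_{N'}(0)=g_{N''}(0)=g^o(0)$ and
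$$\partial g_{N'}=\frac{\chi_z\,\partial g^o}{1-\kappa},\qquad\omega_{N'}=\frac{\chi_z\,\omega^o}{1-\kappa},\qquad\partial g_{N''}=\frac{\varphi_z\,\partial g^o}{\kappa},\qquad\omega_{N''}=\frac{\varphi_z\,\omega^o}{\kappa}.$$
Consequently,
$$(1-\kappa)g_{N'}+\kappa g_{N''}=g^o,\qquad(1-\kappa)\omega_{N'}+\kappa\omega_{N''}=\omega^o\le(1+1/\lambda)\omega_N+\beta_o. \tag{3}$$

The option is *centred at $v$* if both $z$ and $z'$ are $(A,j)$-centres of $v$. We keep a node only if all options on its path from the root are centred at one common vertex. Each vertex accounts for at most $(2\lambda^3)^D\le L^4$ nodes of each depth, so the tree has polynomial size.

**Lemma 4.** *Let $N$ have depth $d$ and amplitude $A$. Then $|\partial g_N|\le\omega_N\le\mu^{2d}$, and $\omega_N$ changes by a factor of at most $(1+1/T_A)^{d+2}$ when $\tau$ changes by one.*

*Proof.* We use induction on $d$. The last bound is preserved under sums, so it holds for $\omega^o$. Multiplication by $\chi_z$ or $\varphi_z$ raises the exponent by one, and amplitudes do not increase. This gives the last bound for the children.

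In particular, $\omega_N$ and $\omega_N\varphi_z$ change by a factor of at most $(1+1/T_A)^\lambda\le1+2\lambda/T_A$ per step. Hence
$$A\mu^2\,|\partial(\omega_N\varphi_z)|\le(2\lambda/\mu)\,\omega_N\le\omega_N/\lambda. \tag{4}$$
Together with (1), this yields $|\partial g^o|\le\omega^o$, and the children inherit this inequality. Finally, $\beta_o\le4\lambda\mu^{2d}$, so the weights of the children are at most $\mu(2+4\lambda)\mu^{2d}\le\mu^{2d+2}$. ∎

### 3.2 The Linear Program

For a pair $(\theta,X)\in\Theta$, consider the following quantities, for all nodes $N$, amplitudes $A'$, vertices $v,y$ and ties $e$:
$$F_N(v)=g_N(\theta(v)),\qquad a_N(v)=\omega_N(\theta(v)),\qquad a_{N,A',y}(v)=(\omega_N\varphi_{A',y})(\theta(v)),$$
$$b_N(e)=x_e\sum_\tau\omega_N(\tau),\qquad b_{N,A',y}(e)=x_e\sum_\tau(\omega_N\chi_{A',y})(\tau).$$
Here $a_N$ bounds the slope of $F_N$ on edges, and $b_N$ bounds its oscillation on ties. We call each of
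$$\bigl(a_{N,A',y}(v),\,m_{A',y}(v)\bigr),\qquad\bigl(b_{N,A',y}(e),\,3\lambda T_{A'}x_e\bigr),\qquad\bigl(b_N(e),\,Lx_e\bigr)$$
a *tracked pair* $(Y_N,w)$. Its first entry depends on the node, and its second does not.

The quantities satisfy the following linear relations. Here $A$ and $d$ are the amplitude and depth of $N$. In (L5)–(L8), $N'$ and $N''$ are the children of an option $o=(j,z,z')$ of $N$.

- **(L1)** All $a$- and $b$-quantities are non-negative. At the root, $F_N=f$, $a_N=1$, and $Y_N\le w$ for every tracked pair.
- **(L2)** For an edge $uv$, taken in either order, $|F_N(u)-F_N(v)|\le(1+1/\lambda)a_N(u)$. Moreover, $m_{A,z}(v)\le(1+\mu^{-2})m_{A,z}(u)$ and $a_{N,A,z}(v)\le(1+\mu^{-2})a_{N,A,z}(u)$.
- **(L3)** For $u,v$ in a tie $e$, both $|F_N(u)-F_N(v)|$ and $A\mu^2|a_{N,A,z}(u)-a_{N,A,z}(v)|$ are at most $b_N(e)$. Moreover, $|m_{A,z}(u)-m_{A,z}(v)|\le x_e$.
- **(L4)** $a_{N,A,z}\le\mu^{2d}m_{A,z}$ and $b_N(e)\le\mu^{2d}Lx_e$.
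- **(L5)** $(1-\kappa)F_{N'}+\kappa F_{N''}=F_N+A\bigl(j+\mu^2a_{N,A,z}+2\lambda(2^jm_{A,z}-R_z-2^jm_{A,z'}+R_{z'})\bigr)$.
- **(L6)** With $r=\beta_o(m_{A,z}+m_{A,z'})$, we have $(1-\kappa)a_{N'}\le(1+1/\lambda)a_N+r$ and $\kappa a_{N''}\le(1+1/\lambda)a_{N,A,z}+r$.
- **(L7)** With $r=6\lambda T_A\beta_ox_e$, we have $(1-\kappa)b_{N'}(e)\le(1+1/\lambda)b_{N,A,z}(e)+r$ and $\kappa b_{N''}(e)\le(1+1/\lambda)b_N(e)+r$.
- **(L8)** $(1-\kappa)Y_{N'}+\kappa Y_{N''}\le(1+1/\lambda)Y_N+\beta_ow$ for every tracked pair.

Indeed, (L1), (L6) and (L7) follow from the definitions and (1). Relations (L2)–(L4) follow from Lemma 4 and (4), since $\theta$ changes by at most one along an edge and is constant on ties with $x_e=0$. Relations (L5) and (L8) follow from (3).

Now regard (L1)–(L8) as a linear system in the unknowns $F,a,b$, with the given vector $(f,x,m)$ substituted. Its size is polynomial in $L$. If it is infeasible, Farkas' lemma gives an inequality that is valid for $\mathcal P$ and violated by $(f,x,m)$. We take a basic certificate, so that its encoding length is polynomial in $L$ independently of the given vector.

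Otherwise we fix a solution. From now on, $F,a,b$ denote this solution, and we use only (L1)–(L8).

### 3.3 The Rounding Procedure

Let $N$ be an inner node. The *score* of the option $o=(j,z,z')$ at a vertex $v$ is
$$P_o(v)=j+\min\{\mu^2a_{N,A,z}(v),3\lambda\}+2\lambda\bigl(\rho_{A,j,z}(v)-\rho_{A,j,z'}(v)\bigr).$$
The options with the same $(j,z)$ form a *row*. Put $P_{j,z}=\max_{z'}P_{(j,z,z')}$ and $P_N=\min_{j,z}P_{j,z}$. Clearly $P_{j,z}\ge j$. If $j\le J_d$ and $z$ attains $\rho_{A,j}(v)$, then
$$P_N(v)\le j+\mu^2a_{N,A,z}(v). \tag{5}$$
Taking $j=J_d$ and using (L4) and (2), we get $0\le P_N\le J_d+1\le\lambda-1$.

The option $o$ is *active* at $v$ if $P_{j,z}(v)\le P_N(v)+1$ and $P_o(v)\ge P_{j,z}(v)-1$. In that case $P_{j,z}(v)\le\lambda$. Hence $o$ is centred at $v$ and $\mu^2a_{N,A,z}(v)\le\lambda$. In particular, at most $\lambda^3$ options are active at $v$. By (2), none of the truncations in $P_o(v)$ takes effect, so (L5) reads
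$$(1-\kappa)F_{N'}(v)+\kappa F_{N''}(v)=F_N(v)+AP_o(v). \tag{6}$$

Each node has a *domain* $W_N$. The root has domain $V$. Both children of $o$ have domain $W_o=\{v\in W_N: o\text{ is active at }v\}$. All nodes with a non-empty domain were kept in the tree.

On $W_N$ we have $a_N\le(1+2/\lambda)^d$. Indeed, on $W_o$ the term $r$ in (L6) is at most $16\lambda^2/\mu^3$ by (2). The bound for a near child follows by induction. For a far child we get $a_{N''}\le\mu(2\lambda/\mu^2+16\lambda^2/\mu^3)\le1$. By (L2), every $F_N$ is therefore $\sigma$-Lipschitz on $W_N$, where
$$\sigma=(1+2/\lambda)^{D+1}\le1+\varepsilon/2.$$

We define random functions $\psi_N$ on $W_N$ from the leaves upwards. All random choices are independent.

- **Leaves.** Put $\psi_N=\sigma\lfloor F_N/\sigma+\xi\rfloor$, with $\xi$ uniform in $[0,1)$.
- **Inner nodes.** For each option $o$, let $\psi_o=\operatorname{mix}(\psi_{N'},\psi_{N''})$ on $W_o$, using the parameters $A$ and $\kappa$. On $W_N\setminus W_o$, let $\psi_o=F_N+AP_o$. Choose $\xi_o$ uniformly from $[0,1/10]$ and put
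$$\psi_N=\min_{j,z}\,\max_{z'}\,\bigl(\psi_{(j,z,z')}+A\xi_{(j,z,z')}\bigr).$$

On $W_N$ we then have
$$|\psi_o-F_N-AP_o|\le\delta A,\qquad|\psi_N-F_N|\le2\lambda A. \tag{7}$$
At a leaf the error is at most $\sigma\le2$. At an inner node, induction, (6) and Lemma 3 bound the first error by $2\lambda A/\mu+2\lambda A\kappa+\kappa A\le\delta A$. The second bound follows from $0\le P_N\le\lambda-1$.

Next we show that essentially one option determines $\psi_N$ around a given vertex $u\in W_N$. Put $M_o=P_o(u)+\xi_o$. Let $M_{j,z}$ be the row maxima of these numbers, and let $M$ be the least row maximum. Call $o=(j,z,z')$ a *contender at $u$* if $M_{j,z}\le M+4\delta$ and $M_o\ge M_{j,z}-4\delta$. Let $q_o$ be the probability of this event. A contender satisfies
$$P_{j,z}(u)\le P_N(u)+\tfrac1{10}+4\delta,\qquad P_o(u)\ge P_{j,z}(u)-\tfrac1{10}-4\delta, \tag{8}$$
so it is active at $u$.

Two contenders have values $M_o$ within $8\delta$ of each other. For a fixed pair of options this has probability at most $160\delta$. Since $c\le1+\binom c2$ for every integer $c\ge0$, we obtain
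$$\sum_oq_o\le1+80\lambda^6\delta\le1+1/\lambda. \tag{9}$$

A set $Q$ with $u\in Q\subseteq W_N$ is *steady* if $P_o$ oscillates by at most $\delta$ on $Q$ for every option of level $j\le P_N(u)+2$.

**Lemma 5.** *If $Q$ is steady, then $Q\subseteq W_o$ for every contender $o$ at $u$. Moreover, on $Q$ the function $\psi_N$ does not change when its defining minimum and maxima are restricted to these contenders.*

*Proof.* Call a row *low* if $j\le P_N(u)+2$, and let $v\in Q$. The scores of low rows change by at most $\delta$ from $u$ to $v$. All other rows have score above $P_N(u)+2$ everywhere. Hence $|P_N(v)-P_N(u)|\le\delta$. By (8), contenders lie in low rows and are active at $v$.

Consider the numbers $(\psi_o(v)-F_N(v))/A+\xi_o$. In low rows they are within $2\delta$ of $M_o$, by (7). Every other row has maximum at least $P_N(u)+2-\delta>M+2\delta$. So a row attaining the minimum at $v$ is low and has $M_{j,z}\le M+4\delta$. In each low row, an option attaining the maximum at $v$ has $M_o\ge M_{j,z}-4\delta$. The claim follows. ∎

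**Lemma 6.** *Every $\psi_N$ is $\sigma$-Lipschitz on $W_N$.*

*Proof.* At a leaf, rounding to multiples of $\sigma$ preserves this property. Let $N$ be inner and let $uv$ be an edge in $W_N$. By (L2), each truncated term of a score changes by at most $3\lambda/\mu^2$ along $uv$. The score therefore changes by at most $(1+4\lambda)3\lambda/\mu^2\le\delta$, so $\{u,v\}$ is steady.

By Lemma 5, $\psi_N$ is given on $\{u,v\}$ by one formula in the mixed functions of the contenders. Mixing, adding constants, minima and maxima all preserve the Lipschitz property, so induction applies. ∎

### 3.4 Conservation of Weight

Fix a vertex $u$, and let all $q_o$ refer to $u$. We give each node a *presence* $\pi(N)$. It is one at the root and zero if $u\notin W_N$. For the children of an option $o$ of a node $N$ with $u\in W_N$, it is
$$\pi(N')=\pi(N)\,q_o\,(1-\kappa),\qquad\pi(N'')=\pi(N)\,q_o\,\kappa.$$
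Let $\mathcal I_d$ be the set of inner nodes of depth $d$. Let $\mathcal L_d$ consist of all nodes of depth $d$ and all leaves of smaller depth. By (9), the total presence of $\mathcal L_d$ is at most $(1+1/\lambda)^d\le2$.

The next lemma is the core of the analysis. A penalty of level $j$ adds weight proportional to $2^j$. However, that level is needed only by nodes whose total presence is proportional to $2^{-j}$.

**Lemma 7.** *The following hold for every $d\le D$.*

1. *For every tracked pair, $\sum_{N\in\mathcal L_d}\pi(N)Y_N\le(1+4/\lambda)^dw\le2w$.*
2. *For every real $r$, the nodes $N\in\mathcal I_d$ with $P_N(u)\ge r$ have total presence at most $16\lambda^2\mu^22^{-r}$.*
3. *$\sum_{N\in\mathcal I_d}\pi(N)\sum_oq_o\beta_o\le1/\lambda$.*

*Proof.* Statement 1 holds for $d=0$ by (L1). We show that statement 1 implies statement 2, that statement 2 implies statement 3, and that together they give statement 1 for $d+1$.

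Statement 2 is trivial unless $1\le r\le J_d+1$. In that range put $j=\lfloor r\rfloor-1$. Fix an amplitude $A$ and a vertex $z$ attaining $\rho_{A,j}(u)$. This vertex is the same for all nodes of amplitude $A$. By (5), each such node with $P_N(u)\ge r$ has $\mu^2a_{N,A,z}(u)\ge1$. By statement 1 and (2), the total presence of these nodes is at most
$$2\mu^2m_{A,z}(u)\le4\lambda\mu^22^{-j}\le16\lambda\mu^22^{-r}.$$
Summing over the at most $\lambda$ amplitudes gives statement 2.

An option of level $j$ with $q_o>0$ requires $P_N(u)\ge j-1$. By (9) and statement 2, the sum in statement 3 is at most
$$\sum_{j<\lambda}\frac{4\lambda2^j}{\mu^3}\cdot2\cdot16\lambda^2\mu^22^{1-j}=\frac{256\lambda^4}{\mu}\le\frac1\lambda.$$

Finally, by (L8), (9) and statement 3, passing from $\mathcal L_d$ to $\mathcal L_{d+1}$ multiplies the sum in statement 1 by at most $(1+1/\lambda)^2$ and adds at most $w/\lambda$. ∎

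**Lemma 8.** *For a tie $e$, let $S_d(A)$ be the sum of $\pi(N)b_N(e)$ over the nodes of depth $d$ and amplitude $A$. Then $S_d(A)\le\mu^5Ax_e$.*

*Proof.* A non-root node of amplitude $A$ is either a far child of a node of amplitude $A$ or a near child of a node of amplitude $\mu A$. By (L7), (9) and Lemma 7(3), far children contribute at most $(1+1/\lambda)^2S_d(A)+6T_Ax_e$ to $S_{d+1}(A)$.

Let $Z$ be the set of $(\mu A,j)$-centres of $u$ over all levels $j$. Then $|Z|\le\lambda^2$, and every option $(j,z,z')$ with $q_o>0$ at a node of amplitude $\mu A$ has $z\in Z$. Near children therefore contribute at most
$$(1+1/\lambda)^2\sum_{z\in Z}\sum_{N\in\mathcal I_d}\pi(N)\,b_{N,\mu A,z}(e)+6T_{\mu A}x_e.$$
By Lemma 7(1), each inner sum is at most $6\lambda T_{\mu A}x_e$. Altogether,
$$S_{d+1}(A)\le(1+1/\lambda)^2S_d(A)+12\lambda^3\mu^4Ax_e.$$
Since $S_0(A)\le\lambda^2Ax_e$ and $D\le\lambda$, we get $S_d(A)\le2(\lambda^2+12\lambda^4\mu^4)Ax_e\le\mu^5Ax_e$. ∎

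### 3.5 The Probability of Breaking a Tie

**Lemma 9.** *The function at the root breaks a tie $e$ with probability at most $\mu^9(x_e+1/L)$. If $x_e\le L^{-15}$, then its expected oscillation on $e$ is at most $(1+\varepsilon)Lx_e$.*

*Proof.* Fix $u\in e$, and write $A_N$ for the amplitude of $N$. An inner node $N$ with $e\subseteq W_N$ is *calm* if
$$b_N(e)\le A_N/\mu\qquad\text{and}\qquad2^{P_N(u)}x_e\le1/(4\mu).$$
By (L3), a score of level $j\le P_N(u)+2$ then oscillates on $e$ by at most $b_N(e)/A_N+4\lambda2^jx_e\le\delta$. So $e$ is steady.

Explore the tree from the root. At a calm node, continue to both children of every option with $q_o>0$. At any other node, stop. By Lemma 5, all explored nodes have $e\subseteq W_N$. Let $\mathcal S$ be the set of nodes where the exploration stops.

Put $p_N=\Pr[\psi_N\text{ breaks }e]$ and $i_N=\mathbb E\operatorname{osc}_e\psi_N$. At a calm node, Lemma 5 bounds $\operatorname{osc}_e\psi_N$ by the sum of $\operatorname{osc}_e\psi_o$ over the contenders. The set of contenders is independent of the functions $\psi_o$. Thus Lemma 3 gives
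$$i_N\le\sum_oq_o\bigl((1-\kappa)i_{N'}+\kappa i_{N''}\bigr),$$
$$p_N\le\sum_oq_o\Bigl((1-\kappa)p_{N'}+\kappa p_{N''}+\frac{2\mu}{A_N}\bigl((1-\kappa)i_{N'}+\kappa i_{N''}\bigr)\Bigr).$$
Amplitudes do not increase along a path, so unrolling these inequalities yields
$$i_{\rm root}\le\sum_{N\in\mathcal S}\pi(N)\,i_N,\qquad p_{\rm root}\le\sum_{N\in\mathcal S}\pi(N)\Bigl(p_N+2\mu D\,\frac{i_N}{A_N}\Bigr). \tag{10}$$

At a leaf the rounding is monotone and unbiased, so $p_N,i_N\le b_N(e)$ by (L3). If $A_N<\mu$, the bracket in (10) is therefore at most $\mu^2b_N(e)/A_N$. Let $\mathcal S'$ consist of the other nodes of $\mathcal S$. For them we use $p_N\le1$ and $i_N\le b_N(e)+4\lambda A_N$, which follows from (7). Their bracket is at most $\mu^2(1+b_N(e)/A_N)$. By Lemma 8,
$$\sum_N\pi(N)\,b_N(e)/A_N\le\lambda^2\mu^5x_e. \tag{11}$$

It remains to bound the presence of $\mathcal S'$. Its nodes are of three kinds.

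- Nodes with $b_N(e)>A_N/\mu$ have total presence at most $\lambda^2\mu^6x_e$, by (11).
- Inner nodes with $2^{P_N(u)}x_e>1/(4\mu)$ have total presence at most $64\lambda^3\mu^3x_e$, by Lemma 7(2).
- A node of depth $D$ is reached by at most $D/3$ near steps, and hence by at least $2D/3$ far steps. By (9), these nodes have total presence at most $2\cdot2^D\kappa^{2D/3}\le2\mu^{-D/3}\le2/L$.

Substituting into (10) gives $p_{\rm root}\le\mu^9(x_e+1/L)$.

Now let $x_e\le L^{-15}$, and note that $\mu^{2D}\le L^{12}$. Every inner node has $b_N(e)\le L^{13}x_e$ by (L4), and $2^{P_N(u)}\le2^{J_d+1}\le2L^{13}$. So all explored inner nodes are calm, and $\mathcal S$ consists of leaves. By (10) and Lemma 7(1),
$$i_{\rm root}\le\sum_{N\in\mathcal L_D}\pi(N)\,b_N(e)\le(1+\varepsilon)Lx_e.\qquad∎$$

**Theorem 1.** *Given a rational vector $(f,x,m)$, one can in expected polynomial time either separate it from $\mathcal P$ by an inequality of encoding length $L^{O(1)}$, or construct a polynomial-time sampler of potentials $\psi$ with the following properties.*

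1. *Always $|\psi(v)-f(v)|\le\varepsilon L$ for all $v$.*
2. *Each tie $e$ is broken with probability at most $\mu^9(x_e+1/L)$.*
3. *Each tie $e$ with $x_e\le L^{-15}$ satisfies $\mathbb E\operatorname{osc}_e\psi\le(1+\varepsilon)Lx_e$.*

*Proof.* If the system of Section 3.2 is infeasible, we separate. Otherwise take $\psi=\psi_{\rm root}/\sigma$, which is a potential by Lemma 6. By (7), $|\psi-f|\le2L/\lambda+(1-1/\sigma)L\le\varepsilon L$. The other two properties follow from Lemma 9. ∎

## 4 Approximation Algorithms for Interdiction Problems

We take $L=\lceil n/\varepsilon\rceil^c$, where the constant $c$ is large enough that $L\ge n\mu^{10}$. Then $\alpha:=\mu^9=(\log n/\varepsilon)^{O(1)}$. We work with the tied graph of Section 2.

Each algorithm specifies a non-empty polytope $\mathcal K$, obtained by adding explicit linear constraints to $\mathcal P$ or to a product of copies of $\mathcal P$. We run the algorithm of Proposition 1 on $\mathcal K$. A query is answered by checking the explicit constraints and then applying Theorem 1 to each copy.

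No point of $\mathcal K$ can be separated. So in expected polynomial time we reach a vector that satisfies the explicit constraints and for which Theorem 1 returns samplers. We call such a vector *roundable*. It need not belong to $\mathcal K$.

The explicit constraints always include $\sum_ec_ex_e\le B$. At most $n$ ties have positive cost, and each costs at most $B$. Hence
$$\sum_ec_e(x_e+1/L)\le2B. \tag{12}$$
All outputs can be verified, so we repeat the sampling until it succeeds. If only one of $B$ and $\Delta$ is given, the other can be guessed within a factor $1+\varepsilon$.

### 4.1 Algorithm for Almost Optimal Distance

**Theorem 2.** *For edge deletion and for vertex deletion in undirected graphs, there is a $\bigl((\log n/\varepsilon)^{O(1)},\,1+\varepsilon\bigr)$-approximation that runs in expected polynomial time.*

*Proof.* Impose $f(s)=0$, $f(t)=L$ and the budget constraint. By Lemma 1, $\mathcal K$ is non-empty. Find a roundable vector, sample $\psi$, and delete the ties it breaks.

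We have $\psi(t)-\psi(s)\ge(1-2\varepsilon)L$. By Lemma 1, the remaining distance is at least $(1-3\varepsilon)\Delta$. By (12), the expected cost is at most $2\alpha B$, so the cost is at most $4\alpha B$ with probability at least $1/2$. Rescaling $\varepsilon$ finishes the proof. ∎

### 4.2 Algorithm for an Almost Exact Budget

To save on the budget, we keep only a narrow range of the values of $\psi$. For this we need to control the oscillation on every tie, which we achieve by subdividing the ties.

**Theorem 3.** *For edge deletion in undirected graphs, there is a $\bigl(1+\varepsilon,\,(\log n/\varepsilon)^{O(1)}\bigr)$-approximation that runs in expected polynomial time.*

*Proof.* Let $K=L^{15}$. Enlarge each tie $e=\{u,v\}$ by new vertices to $\{u=u_0,u_1,\dots,u_K=v\}$, keeping its cost. Add the *links* $e_i=\{u_{i-1},u_i\}$ as ties of cost zero. There are still at most $L^{20}$ vertices and ties.

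Impose the constraints of Theorem 2, and $x_{e_i}\le x_e/K$ for all links. To see that $\mathcal K$ is non-empty, take the potential that Lemma 1 gives for a solution. Extend it so that, within each tie of the solution, it changes only on the $i$-th link. The average of the resulting $K$ vectors lies in $\mathcal K$.

Find a roundable vector and sample $\psi$. Property 3 of Theorem 1 applies to all links. Summing over the links of $e$ gives $\mathbb E\operatorname{osc}_e\psi\le(1+\varepsilon)Lx_e$.

Put $h=\varepsilon L/\alpha$ and choose $r$ uniformly from $[\varepsilon L,(1-2\varepsilon)L]$. The truncation $\bar\psi=\min\{r+h,\max\{r,\psi\}\}$ is a potential with $\bar\psi(t)-\bar\psi(s)=h$. Delete the edges of $G$ whose ties it breaks. Since $h\ge2n$, Lemma 1 shows that the remaining distance is at least $\varepsilon\Delta/(2\alpha)$.

The truncation breaks $e$ only if $\psi$ breaks $e$ and $[r,r+h]$ meets $[\min_e\psi,\max_e\psi]$. This has probability at most
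$$\frac{\mathbb E\operatorname{osc}_e\psi+h\Pr[\psi\text{ breaks }e]}{(1-3\varepsilon)L}\le\frac{(1+\varepsilon)x_e+\varepsilon(x_e+1/L)}{1-3\varepsilon}.$$
By (12), the expected cost is at most $(1+9\varepsilon)B$. By Markov's inequality, the cost is at most $(1+10\varepsilon)B$ with probability at least $\varepsilon/2$. Again we rescale $\varepsilon$. ∎

### 4.3 Algorithm for Several Terminal Pairs

**Theorem 4.** *Suppose that deleting edges, or non-terminal vertices, of total cost at most $B$ puts each of $k$ pairs $(s_i,t_i)$ at distance at least $\Delta$. In expected polynomial time one can find a deletion set of cost $(\log n)^{O(1)}B$ that puts each pair at distance $\Omega(\Delta/\log2k)$.*

*Proof.* Let $Z$ be the set of terminals, and put $\varepsilon=1/(20\lceil\log2k+3\rceil)$. Take one copy $(f^z,x,m^z)\in\mathcal P$ for each $z\in Z$, all with the same $x$. Impose the budget constraint and
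$$f^z(z)=0,\qquad f^z(s_i)+f^z(t_i)\ge L,\qquad|f^z(u)-f^z(v)|\le Lx_e\quad(u,v\in e).$$
For a solution $X^\star$, the potentials $\min\{L,d_{X^\star}(z,\cdot)\}$ show that $\mathcal K$ is non-empty.

Find a roundable vector and sample the potentials $\psi^z$. Independently, let each $r_z$ be $5\varepsilon L$ times a fresh geometric variable. Put $\Psi=\min_z(\psi^z-r_z)$, which is a potential. Call $z$ *close at $v$* if $\psi^z(v)-r_z\le\Psi(v)+\varepsilon L$. Let $X$ consist of the ties $e$ with $x_e>\varepsilon$, and of those that are broken by some $\psi^z$ for which $z$ is close at a vertex of $e$.

**Cost.** Let $x_e\le\varepsilon$ and fix $u\in e$. On $e$, each $\psi^z$ is within $2\varepsilon L$ of $f^z(u)$. So if $z$ is close at a vertex of $e$, then $f^z(u)-r_z$ is within $5\varepsilon L$ of the least such value. By Lemma 2, at most four terminals have this property in expectation, and the property is independent of the sampled potentials. Hence $\Pr[e\in X]\le4\alpha(x_e+1/L)$. The same bound is trivial if $x_e>\varepsilon$. By (12), the expected cost is at most $8\alpha B$.

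**Distance.** With probability at least $7/8$, all $r_z$ are at most $L/4$. Assume this holds.

The function $\Psi$ is constant on each tie $e\notin X$. Indeed, if $z$ attains $\Psi$ at $v\in e$, then $\psi^z$ is constant on $e$, so $\Psi(v')\le\Psi(v)$ for all $v'\in e$.

Suppose that $d_X(s_i,t_i)\le\varepsilon L/2$, and let $z$ attain $\Psi(s_i)$. Follow a shortest route from $s_i$ to $t_i$. The difference $\psi^z-r_z-\Psi$ starts at zero and grows by at most two along an edge. As long as $z$ is close, neither $\psi^z$ nor $\Psi$ changes inside a tie outside $X$. By induction, $z$ is close along the whole route, and $\psi^z(t_i)\le\psi^z(s_i)+\varepsilon L/2$.

On the other hand,
$$\psi^z(s_i)=\Psi(s_i)+r_z\le\psi^{s_i}(s_i)+r_z\le\varepsilon L+L/4.$$
Therefore
$$(1-2\varepsilon)L\le\psi^z(s_i)+\psi^z(t_i)\le L/2+5\varepsilon L/2,$$
a contradiction. By Lemma 1, every pair has distance at least $\varepsilon\Delta/4$ in $G-X$. With probability at least $3/8$, this holds and the cost is at most $16\alpha B$. ∎

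## 5 Discussion

We showed that distance interdiction in undirected graphs admits polylogarithmic bicriteria approximations. For edge deletion, either criterion can be kept within $1+\varepsilon$. The exponents in our bounds are large, and we made no attempt to optimize them.

Our method does not give a polylogarithmic ratio with the exact budget or the exact distance. It also does not cover directed graphs. The penalties that select a centre are not monotone in $\theta$, so they rely on the Lipschitz condition holding in both directions of an edge. A monotone replacement would be a natural step towards a polylogarithmic approximation for the general difference constraints of [4].
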